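\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
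\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\begin{abstract}
Let $X$ be a variety with symplectic singularities. We prove that the $\DD$-module $M(X)$ of Etingof and Schedler, which governs Poisson traces on $X$, is semisimple and regular: it is a direct sum of intermediate extensions of local systems with finite monodromy on the symplectic leaves. We also prove a Cartier isomorphism for the reduction modulo $p$ of the intersection cohomology $\DD$-module of any normal affine variety. For $X=\Spec A$, these results compute the zeroth Poisson homology of $A$ modulo every large prime from data in characteristic zero. This was previously known for quotient singularities. When $X$ is a cone we obtain a formula for the Hilbert series, and we settle a question of Chen, Etingof, Jordan and Zhang on its dependence on $p$. The rational functions which make up the series depend only on a congruence class of $p$, and they do depend on it, even for quotient singularities. For general Poisson cones with finitely many leaves, they can detect the supersingular primes of an elliptic curve.
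\end{abstract}

\title{Poisson traces on symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The {\it zeroth Poisson homology} of a Poisson algebra $A$ is the space $HP_0(A)=A/\{A,A\}$, and linear functionals on it are called {\it Poisson traces}. Etingof and Schedler \cite{ES1} realized $HP_0(A)$ as the underived direct image to a point of a $\DD$-module $M(X)$ on $X=\Spec A$. This module is holonomic if $X$ has finitely many symplectic leaves, but it need not be semisimple or regular.

The Poisson varieties of most interest in representation theory have symplectic singularities. Examples are quotients of symplectic vector spaces by finite groups, normalized nilpotent orbit closures, quiver varieties and slices in affine Grassmannians. For quotients, $M(X)$ was decomposed in \cite[Theorem 4.13]{ES1}. If $X$ has a symplectic resolution $\rho:\widetilde X\to X$, it was conjectured in \cite{ES2} that $M(X)\cong\rho_+\omega_{\widetilde X}$. As explained in \cite{ES3}, this combines two assertions: that the two modules have the same composition factors, and that $M(X)$ is semisimple. For cones, Proudfoot and Schedler \cite{PS} deduced the second assertion from the first.

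In characteristic $p$, the space $HP_0$ is usually infinite dimensional. Chen, Etingof, Jordan and Zhang \cite{CEJZ} computed it, for large $p$, for quasihomogeneous surfaces in $\mathbb A^3$ with an isolated singularity and for quotient singularities. For Poisson cones with finitely many leaves they wrote its Hilbert series in the form
\begin{equation}\label{shape}
H_{A,\pp}(t)=\sum_j t^{m_j}f_{j,\pp}(t^p),
\end{equation}
and asked whether the functions $f_{j,\pp}$ are independent of the prime $\pp$ once $p$ is large \cite[Question 2.11]{CEJZ}.

This paper treats all symplectic singularities, in characteristic zero and in large characteristic. Our first main result (Theorem \ref{th1}) is the decomposition
$$
M(X)\cong\bigoplus_S IC(S,L_S),
$$
where $S$ runs over the leaves and each $L_S$ is trivialized by a finite cover. We do not assume that $X$ is a cone or that it has a symplectic resolution. In particular, the semisimplicity assertion of the conjecture always holds. Our second main result (Theorem \ref{th2}) computes the direct image to a point of the reduction modulo $p$ of the intersection cohomology $\DD$-module of any normal affine variety. Our third main result (Theorem \ref{th3}) combines the two into a formula for $HP_0(A_\pp)$. For cones with symplectic singularities, it shows that the $f_{j,\pp}$ depend only on $p$ modulo a fixed integer. Two examples show that the answer to the question of \cite{CEJZ} is negative, and that even periodicity fails without the hypothesis on the singularities.

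Theorem \ref{th1} has two ingredients. The first is an argument over the function field of a leaf, which shows that $L_S$ has algebraic flat sections. The second is the vanishing of odd local intersection cohomology. Its use to split extensions follows \cite[Section 3]{PS}, where the argument is credited to Mautner. For varieties with a symplectic resolution the vanishing is due to Kaledin \cite{Ka1,Ka2}, and the underlying symmetry of the intersection complex was established under additional hypotheses by Tighe \cite{Ti1,Ti2} and Xin \cite{Xi}. Lacking a published reference for the general case, we prove what we need. Theorem \ref{th2} is deduced from the theorem of Deligne and Illusie \cite{DI}. Related results are the decomposition theorems of \cite{SZ,Zh}, for a normal crossing boundary in a smooth variety, and Dodd's work \cite{Do} on Hodge modules in mixed characteristic.

As in \cite{CEJZ}, the Poisson homology of the transverse slices in characteristic zero is an input to our formulas. We do not compute it, so we make no claim about the first assertion of the conjecture. We also give no effective bound on $p$.

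Section 2 collects background, and Section 3 states the main results. Theorems \ref{th1} and \ref{th2} are proved in Sections 4 and 5. Section 6 contains the two examples on the dependence on $p$.

\section{Preliminaries}

\subsection{Symplectic singularities}

A normal complex variety $X$ has {\it symplectic singularities} \cite{Be} if its regular locus carries a symplectic form $\sigma$ whose pullback to a resolution is regular. By \cite[Theorem 6]{Na}, the last condition holds if and only if $X$ has rational Gorenstein singularities. Such an $X$ is Poisson and has finitely many symplectic leaves, and the normalization of the closure of each leaf again has symplectic singularities \cite[Theorems 2.3, 2.5]{Ka1}. Parts (i) and (iii) of the next lemma are variants of \cite[Theorem 2.3]{Ka1} and \cite[Proposition 5.5]{PS}.

\begin{lemma}\label{local}
Let $X$ have symplectic singularities, let $S$ be a leaf, and let $x\in S$.

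(i) There is a locally closed subvariety $N\ni x$ with symplectic singularities such that the analytic germ of $X$ at $x$ is isomorphic to that of $N\times\CC^{\dim S}$. Each leaf $S'$ corresponds to $(S'\cap N)\times\CC^{\dim S}$.

(ii) The normalization $Z$ of $\overline S$ in a connected finite \'etale cover of $S$ has symplectic singularities.

(iii) Every continuous Poisson derivation of $\widehat\OO_{X,x}$ is Hamiltonian.
\end{lemma}

\begin{proof}
(i) Choose functions $f_i$ which vanish at $x$ and restrict to coordinates on $S$, and let $N$ be their zero scheme. The matrix $(\{f_i,f_j\})$ is invertible near $x$. So there are vector fields $v_i$, linear combinations of the $\{f_j,-\}$ with function coefficients, such that $v_i(f_j)=\delta_{ij}$. They are tangent to all leaves, and the composition of their flows gives the isomorphism. Thus $N$ has rational Gorenstein singularities near $x$. The form $\sigma$ is nondegenerate on $N_{\rm reg}=N\cap X_{\rm reg}$, since the above matrix is invertible.

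(ii) Leaves have even dimension, so $Z$ is \'etale in codimension one over the normalization of $\overline S$. Hence $Z$ has trivial canonical class and canonical singularities, which are rational and Gorenstein \cite[5.20, 5.22]{KM}. The symplectic form of the cover extends over a set of codimension at least two to a symplectic form on $Z_{\rm reg}$.

(iii) Contraction with $\sigma$ identifies Poisson derivations with closed elements of the completed module of reflexive $1$-forms. Let $\rho:Y\to X$ be a resolution and $\widehat Y$ its completion along $\rho^{-1}(x)$. Reflexive forms extend to $Y$ \cite[Corollary 1.8]{KS}. So, by the theorem on formal functions, we must show that $H^0(\widehat Y,\Omega^\bullet)$ is exact in degree one. Its first cohomology embeds in $H^1_{DR}(\widehat Y)$, which equals $H^1(\rho^{-1}(x),\CC)$ by \cite{Ha}. This group vanishes by the exponential sequence, since $R^1\rho_*\OO_Y=0$.
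\end{proof}

\subsection{The $\DD$-module $M(X)$}

We use right $\DD$-modules. A {\it local system} on a smooth variety $S$ is an $\OO$-coherent $\DD$-module, and it is {\it trivial} if it is a sum of copies of $\omega_S$. We write $IC(S,L)$ for the intermediate extension of $L$, and $IC(Z)$ for that of $\omega_{Z_{\rm reg}}$.

Let $X=\Spec A$ be a Poisson variety, embedded with ideal $I$ in an affine space $V$ with coordinates $x_i$. Lift the brackets $\{x_i,x_j\}$ to an antisymmetric matrix $(b_{ij})$ of functions on $V$, and put $\xi_i=\sum_jb_{ij}\partial_j$. Then
$$
M(X)=\Big(I\DD_V+\sum_i\xi_i\DD_V\Big)\Big\backslash\DD_V .
$$
By antisymmetry, every function $f$, polynomial or formal, satisfies
\begin{equation}\label{ham}
\sum_i(\partial_if)\,\xi_i=\sum_i\xi_i\circ(\partial_if).
\end{equation}
So the generator of $M(X)$ is killed by every vector field which is tangent to $X$ and Hamiltonian on it, and our definition agrees with that of \cite{ES1}. The construction is local on $X$, and so extends to nonaffine varieties. For a $\DD_V$-module $M$ we put $\pi_0(M)=M\otimes_{\DD_V}\OO_V$. Then $\pi_0(M(X))=HP_0(A)$ in any characteristic.

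Suppose that $X$ is a complex variety with symplectic singularities. Then $M(X)$ is holonomic, and its composition factors are intermediate extensions of local systems on leaves \cite[Proposition 4.1]{ES1}. Given a leaf $S$, restrict to an open set which contains $S$ as a closed subset. The largest quotient of $M(X)$ supported on $S$ is then the direct image of a local system $L_S$. The fiber of $L_S$ is $HP_0$ of the formal transverse slice to $S$ \cite[Proposition 4.10]{ES1}.

\subsection{Reduction modulo $p$}

Let $F\subset\CC$ be a number field, which we enlarge whenever convenient. Let $\pp$ be a prime of $F$ over $p$, and $k$ an algebraic closure of its residue field. For an object of finite type over $F$, the subscript $\pp$ denotes the base change to $k$ of an integral model. Any two models give the same result for almost all $\pp$. In characteristic $p$, the symbol $\DD_V$ denotes the Weyl algebra, without divided powers. Then $\pi_0$ takes values in $\OO_V^p$-modules.

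For a $k$-vector space $W$, let $W^{(1)}=k\otimes_{{\rm Fr},k}W$ be its Frobenius twist. Twisting raises the eigenvalues of an operator to the $p$-th power, and multiplies degrees by $p$. It turns $\OO_V$-modules into $\OO_V^p$-modules.

We say that $X=\Spec A$ is a {\it cone} if $A$ is $\ZZ_+$-graded, $A[0]$ is the ground field, and the bracket is homogeneous. In this case $H_{A,\pp}(t)$ denotes the Hilbert series of $HP_0(A_\pp)$.

\section{Main results}

\subsection{The structure of $M(X)$}

\begin{theorem}\label{th1}
Let $X$ be a complex variety with symplectic singularities. For every leaf $S$, the local system $L_S$ becomes trivial on a finite \'etale cover of $S$, and
$$
M(X)\cong\bigoplus_SIC(S,L_S).
$$
In particular, $M(X)$ is semisimple and has regular singularities.
\end{theorem}

The proof is in Section 4. Recall that the {\it Poisson--de Rham homology} $HP^{DR}_j(X)$ is the cohomology in degree $-j$ of the derived direct image of $M(X)$ to a point. For $X=\Spec A$ and $j=0$, it is $HP_0(A)$.

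\begin{corollary}
(i) $HP^{DR}_j(X)\cong\bigoplus_S IH^{\dim S-j}(\overline S,L_S)$.

(ii) If $X$ is affine and $\rho:\widetilde X\to X$ is a projective symplectic resolution, then $\rho_+\omega_{\widetilde X}$ is a direct summand of $M(X)$.
\end{corollary}

\begin{proof}
Part (i) is immediate. For (ii), $\rho_+\omega_{\widetilde X}$ is the semisimplification of a quotient of $M(X)$ by \cite[Proposition 2.1]{PS}.
\end{proof}

\subsection{Intersection cohomology modulo $p$}

Let $Z$ be a normal affine variety of dimension $d$ over $F$, and $\nu:Z\to V$ a finite morphism to an affine space. Let $G$ be either a finite group $\Gamma$ or a product $\Gamma\times\Gm$. Suppose that $G$ acts on $Z$ and that $\nu$ is equivariant, with $\Gamma$ acting trivially and $\Gm$ linearly on $V$.

Choose an equivariant projective resolution $\rho:Y\to Z$ which is an isomorphism over $Z_{\rm reg}$, such that $E=\rho^{-1}(Z_{\rm sing})$ is a simple normal crossing divisor. Let $\widetilde E$ be the disjoint union of the components of $E$, and put
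$$
\sH(Z)=\bigoplus_{q=0}^d\Ker\Big(H^q(Y,\Omega_Y^{d-q})\to H^q(\widetilde E,\Omega_{\widetilde E}^{d-q})\Big).
$$
This is a finitely generated equivariant $\OO_Z$-module. It does not depend on $Y$ (Remark \ref{intrinsic}).

\begin{theorem}\label{th2}
For almost all $\pp$, there is a $G(k)$-equivariant isomorphism of $\OO_V^p$-modules
$$
\pi_0\big((\nu_+IC(Z))_\pp\big)\cong\sH(Z)_\pp^{(1)}.
$$
\end{theorem}

The proof is in Section 5. For smooth $Z$ we have $\sH(Z)=H^0(Z,\omega_Z)$, and the theorem is the Cartier isomorphism in top degree.

\subsection{Poisson traces modulo $p$}

Let $X=\Spec A\subset V$ be a variety over $F$ with symplectic singularities. For each leaf $S$, choose a connected finite Galois \'etale cover of $S$ which trivializes $L_S$. Let $\Gamma_S$ be its group, and $\nu_S:Z_S\to X$ the normalization of $\overline S$ in it. After enlarging $F$, all these are defined over $F$. Put
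$$
K_S=\Hom_\DD\big(\nu_{S+}IC(Z_S),M(X)\big).
$$
By Theorem \ref{th1}, this is the fiber of $L_S$, that is, $HP_0$ of the slice to $S$, with the monodromy action of $\Gamma_S$.

Suppose that $X$ is a cone, embedded by homogeneous generators. Let $e$ be a common multiple of the exponents of the groups $\Gamma_S$. After composition with $t\mapsto t^e$, the action of $\Gm$ on $S$ lifts uniquely to the cover. The lift commutes with $\Gamma_S$ and extends to $Z_S$. Both $M(X)$ and $IC(Z_S)$ are weakly equivariant, so $K_S$ and $\sH(Z_S)$ are graded by $\frac1e\ZZ$. For $g\in\Gamma_S$, let $\kappa_S(g,t)$ and $\eta_S(g,z)$ be the graded traces of $g$ on $K_S$ and on $\sH(Z_S)$.

\begin{theorem}\label{th3}
For almost all $\pp$, there is an isomorphism of $A_\pp^p$-modules
$$
HP_0(A_\pp)\cong\bigoplus_S\Big(K_{S,\pp}\otimes\sH(Z_S)_\pp^{(1)}\Big)^{\Gamma_S}.
$$
If $X$ is a cone, it preserves the gradings, and
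\begin{equation}\label{mainform}
H_{A,\pp}(t)=\sum_S\frac1{|\Gamma_S|}\sum_{g\in\Gamma_S}\kappa_S(g,t)\,\eta_S(g^p,t^p).
\end{equation}
\end{theorem}

\begin{proof}
The evaluation map
$$
\bigoplus_S\big(K_S\otimes\nu_{S+}IC(Z_S)\big)^{\Gamma_S}\to M(X)
$$
is defined over $F$, and is graded if $X$ is a cone. It is an isomorphism by Theorem \ref{th1}, so it remains one modulo almost all $\pp$. For $p$ prime to $|\Gamma_S|$, taking invariants commutes with reduction and with $\pi_0$. Now apply Theorem \ref{th2}. Formula (\ref{mainform}) follows by averaging Brauer characters, since the Frobenius twist replaces the value of a character at $g$ by its value at $g^p$.
\end{proof}

Collecting powers of $t$ in the polynomials $\kappa_S$, we obtain

\begin{corollary}\label{periodic}
For a cone with symplectic singularities and large $p$, equation (\ref{shape}) holds with $m_j\in\frac1e\ZZ$ the degrees occurring in the spaces $K_S$, and with $f_{j,\pp}(z)$ rational functions of $z^{1/e}$ which depend only on $p$ modulo $e$.
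\end{corollary}

\begin{example}
Let $X=U/G$, where $U$ is a symplectic vector space and $G\subset Sp(U)$ is finite. The leaves correspond to conjugacy classes of stabilizers $P$ of points of $U$. Let $U_P$ be the $P$-invariant complement of $U^P$. By \cite[Theorem 4.13]{ES1}, we may take $Z_S=U^P$ and $\Gamma_S=N(P)/P$, and $K_S$ is $HP_0(F[U_P]^P)$ with degrees lowered by $\dim U^P$. Theorem \ref{th3} becomes \cite[Corollary 3.8]{CEJZ}:
\begin{equation}\label{quot}
HP_0(A_\pp)\cong\bigoplus_P\Big(HP_0(F[U_P]^P)_\pp\otimes F[U^P]^{(1)}_\pp\Big)^{N(P)},
\end{equation}
where the degrees in the summand of $P$ are raised by $(p-1)\dim U^P$.
\end{example}

\begin{example}
Let $X$ be a cone of dimension $2n$ with an isolated symplectic singularity, and let the bracket have degree $-\ell$. There are two leaves, and both groups $\Gamma_S$ may be taken trivial. For the open leaf, $K_S$ is the line in degree $-n\ell$, since the generator of $M(X)$ maps to $\sigma^n$. So
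$$
H_{A,\pp}(t)=h_{HP_0(A)}(t)+t^{-n\ell}\,h_{\sH(X)}(t^p),
$$
where $h$ denotes the Hilbert series in characteristic zero.
\end{example}

\section{Proof of Theorem \ref{th1}}

\subsection{The local systems $L_S$}

\begin{proposition}\label{finite}
The local system $L_S$ becomes trivial on a finite \'etale cover of $S$.
\end{proposition}

\begin{proof}
Let $r$ be the rank of $L_S$, and $\Lambda$ an algebraic closure of $\CC(S)$. It suffices to find $r$ independent $\DD$-module maps $L_S\to\omega_S\otimes\Lambda$. Indeed, $L_S$ is then regular with finite monodromy, so it is trivial on the cover defined by the kernel of the monodromy. We may therefore assume that $X\subset V$ is affine and that $S$ is closed in $X$.

Let $y$ be a point of $S$ with values in $\CC$ or in $\Lambda$, and $\widehat\OO_y$ the completed local ring of $V$ at $y$ over that field. Let $\delta_y$ be the local cohomology along $S$, in degree $\dim V-\dim S$, of the module of top forms over $\widehat\OO_y$. This is a right $\DD_V$-module, on which a vector field acts by minus the Lie derivative. The space $\Sol_y=\Hom_{\DD_V}(M(X),\delta_y)$ has two descriptions.

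(a) By (\ref{ham}), it consists of the elements of $\delta_y$ which are killed by $I$ and by all formal vector fields that are tangent to $X$ and Hamiltonian on it.

(b) The module $\delta_y$ is supported on $S$. So, by Kashiwara's equivalence,
$$
\Sol_y=\Hom_{\DD_S}(L_S,\omega_S\otimes\widehat\OO_{S,y}).
$$
In particular, it has dimension $r$ over the field in question.

Fix $x\in S(\CC)$. Any other point of $S(\CC)$ can be reached from $x$ by finitely many Hamiltonian flows. Lifting them to $V$, we get an isomorphism between the formal neighborhoods in $V$ of the two points, which preserves $X$, $S$ and the bracket.

Let $\theta\in S(\Lambda)$ be the tautological point. Let $k_0\subset\CC$ be a countable algebraically closed field over which $X$, $S$, $x$ and the bracket are defined. The fields $\Lambda$ and $\CC$ are isomorphic over $k_0$, as both have transcendence degree continuum. Such an isomorphism fixes $x$ and takes $\theta$ to a point of $S(\CC)$. From now on regard $x$ as a $\Lambda$-point. We obtain a $\Lambda$-linear isomorphism
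$$
\Phi:\widehat\OO_x\to\widehat\OO_\theta
$$
which preserves $X$, $S$ and the bracket. By (a), it identifies $\Sol_x$ with $\Sol_\theta$. The same isomorphism of fields shows that Lemma \ref{local}(iii) holds over $\Lambda$.

A derivation $\partial$ of $\Lambda$ over $\CC$ acts on $\OO_V\otimes_\CC\Lambda$ through the second factor. It extends by continuity to derivations $\partial_x$ of $\widehat\OO_x$ and $\partial_\theta$ of $\widehat\OO_\theta$. These preserve $X$, $S$ and the bracket, and they act on $\delta_x$ and $\delta_\theta$ by Lie derivatives. The difference $\Phi^{-1}\partial_\theta\Phi-\partial_x$ is $\Lambda$-linear. It is therefore a formal vector field, tangent to $X$ and Poisson on it. By Lemma \ref{local}(iii) it is Hamiltonian on $X$, so by (a) it kills $\Sol_x$. Now $\Sol_x$ has a basis defined over $\CC$, which is killed by all $\partial_x$. Hence $\Sol_\theta$ has a basis which is killed by all $\partial_\theta$.

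Choose \'etale coordinates $s_i$ on $S$. Then $\widehat\OO_{S,\theta}=\Lambda[[\tau]]$, where $\tau_i=s_i\otimes1-1\otimes s_i$. The elements killed by all $\partial_\theta$ are the Taylor series $\sum_\alpha\frac{\partial^\alpha\lambda}{\partial s^\alpha}\frac{\tau^\alpha}{\alpha!}$ with $\lambda\in\Lambda$. They form a copy of $\Lambda$ with its usual action of vector fields on $S$. So, by (b), our basis consists of $r$ independent maps $L_S\to\omega_S\otimes\Lambda$.
\end{proof}

\subsection{Stalks of the intersection complex}

Let $X$ have symplectic singularities and dimension $2n$, and let $IC^H$ be its intersection cohomology Hodge module, of weight $2n$. Write $IH^j_x$ for the cohomology in degree $j-2n$ of its stalk at $x$, and put
$$
\II^a=\gr^F_{-a}DR(IC^H)[a-2n]\in D^b_{\rm coh}(X).
$$
On the regular locus, $\II^a=\Omega^a$. We use the following facts from Saito's theory \cite{Sa1,Sa2}; see also \cite[Sections 4 and 8]{KS} and \cite{PP}.

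\begin{itemize}
\item[(H1)] $\HH^q\II^a=0$ unless $a\ge0$, $q\ge0$ and $a+q\le2n$.
\item[(H2)] $R\mathcal Hom(\II^a,\omega_X)\cong\II^{2n-a}$. So, by local duality at a scheme point $y$ of codimension $h$, the group $H^j_y(\II^a)$ is the Matlis dual of $(\HH^{h-j}\II^{2n-a})_y$.
\item[(H3)] For a resolution $\rho:Y\to X$, the complex $\II^a$ is a direct summand of $R\rho_*\Omega^a_Y$, compatibly with their identification on the regular locus.
\item[(H4)] The Hodge filtration gives a spectral sequence $E_1^{a,q}=(\HH^q\II^a)^{\rm an}_x\Rightarrow IH^{a+q}_x$.
\item[(H5)] The analytification of $\II^a$ depends only on the complex space $X$, and on a product $N\times\CC^m$ it is $\bigoplus_b\II_N^{a-b}\boxtimes\Omega^b$.
\end{itemize}

For $a<n$, multiplication by $\sigma^{n-a}$ on $Y$ and (H3) give a morphism $s_a:\II^a\to\II^{2n-a}$, which is invertible on the regular locus.

\begin{lemma}\label{vanish}
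(i) Along a leaf of codimension $2c>0$, we have $\HH^q\II^a=0$ for all $a$ and all $q\ge c$.

(ii) The morphisms $s_a$ are invertible.
\end{lemma}

\begin{proof}
We first show that, on any open set, (i) implies (ii). Suppose that the cone $C$ of $s_a$ is nonzero, and let $y$ be a generic point of its support. Then $y$ lies in a leaf of some codimension $2c>0$. By (i), $(\HH^qC)_y=0$ for $q\ge c$. Since $y$ has codimension at least $2c$, (i) and (H2) give $H^j_y(\II^b)=0$ for all $b$ and all $j\le c$. Hence $H^j_y(C)=0$ for $j<c$. But the cohomology of $C_y$ has finite length, so $H^j_y(C)=(\HH^jC)_y$. Thus $C_y=0$, a contradiction.

We prove (i) by induction on $n$. By Lemma \ref{local}(i), (H5) and the induction hypothesis, it holds along leaves of positive dimension. Let $x$ be a one-point leaf, and $U$ its punctured local spectrum. By the previous paragraph, the $s_a$ are invertible on $U$. For all $b$ and $j$ we have an exact sequence
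$$
(\HH^{j-1}\II^b)_x\to H^{j-1}(U,\II^b)\to H^j_x(\II^b)\to(\HH^j\II^b)_x .
$$

Let $q\ge n$ and $a+q<2n$, so that $a<n$. Put $j=2n-q$ and $b=2n-a$. The group $H^j_x(\II^a)$ is dual to $(\HH^q\II^b)_x$, which vanishes since $b+q>2n$. So the first arrow of the sequence is surjective for $\II^a$. Since $s_a$ is defined at $x$ and invertible on $U$, it is also surjective for $\II^b$. Therefore $H^j_x(\II^b)$ embeds in $(\HH^j\II^b)_x$, which vanishes since $b+j>2n$. By duality, $(\HH^q\II^a)_x=0$.

It follows that, in the rows $q\ge n$ of the spectral sequence (H4), only terms of total degree $2n$ can be nonzero. A differential leaving such a term lands in total degree $2n+1$. A differential arriving at it starts in total degree $2n-1$, in a row $q\ge n$. Both vanish. So these terms are subquotients of $IH^{2n}_x$, which is zero by the support condition for the intersection complex. This proves (i) at $x$.
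\end{proof}

\begin{lemma}\label{parity}
$IH^j_x=0$ for all odd $j$ and all $x\in X$.
\end{lemma}

\begin{proof}
By Lemma \ref{vanish}(ii) and (H1), $\HH^q\II^a=0$ for $q>a$. Let $j=2b-1$. Then $E_1^{a,j-a}=0$ for $a<b$, so every class in $IH^j_x$ comes from the step $F_{-b}$ of the de Rham complex. The adjunction map $IC^H\to i_{x*}i_x^*IC^H$ induces a filtered map of de Rham complexes, which is an isomorphism on stalk cohomology at $x$. Hence the mixed Hodge structure on $IH^j_x$ satisfies $F^bIH_x^j=IH_x^j$. By Hodge symmetry, all its weights are at least $2b$. They are also at most $j$, because $IC^H$ is pure. So $IH^j_x=0$.
\end{proof}

\subsection{End of the proof}

We prove the decomposition on open unions of leaves, adding one leaf at a time. So we may assume that $i:S\to X$ is a closed leaf and that the decomposition holds on $X\setminus S$. Put
$$
P=\bigoplus_{S'\ne S}IC(S',L_{S'}).
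$$
This is the intermediate extension of $M(X)|_{X\setminus S}$. So there are submodules $M_1\subset M_2\subset M(X)$ with $M_2/M_1=P$, such that $M_1$ and $M(X)/M_2$ are supported on $S$.

By Proposition \ref{finite} and Lemma \ref{local}(ii), $P$ is a direct summand of a sum of modules $\nu_+IC(Z)$, where $\nu$ is finite and $Z$ has symplectic singularities. Thus $P$ is regular, and by Lemma \ref{parity} the corresponding perverse sheaf has stalks only in even degrees. By Lemma \ref{local}(i), its cohomology sheaves are locally constant along $S$. Since $\dim S$ is even, the complex of $\DD$-modules $i^*P$ has cohomology only in even degrees. These degrees are negative, as $P$ is an intermediate extension. So they are at most $-2$.

Consequently, for every holonomic module $L$ on $S$,
$$
\Ext^1(P,i_+L)=\Hom(i^*P,L[1])=0.
$$
The same argument applies to the dual of $P$, so $\Ext^1(i_+L,P)=0$. Hence $P$ is a direct summand of both $M_2$ and $M(X)/M_1$, and therefore of $M(X)$. The complement is the largest quotient of $M(X)$ supported on $S$, which is $i_+L_S$. Finally, a local system which is trivialized by a finite cover is regular and semisimple. This proves Theorem \ref{th1}.

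\section{Proof of Theorem \ref{th2}}

The plan is to identify the left hand side with the kernel of a restriction map in de Rham cohomology, and then to apply the theorem of Deligne and Illusie.

Let $\phi=\nu\rho:Y\to V$. Consider the complex of right $\DD_V$-modules
$$
\KK(Y)=R\phi_*(\Omega_Y^\bullet\otimes\phi^*\DD_V)[d],
$$
and define $\KK(\widetilde E)$ in the same way, with the same shift. Restriction of forms gives a morphism $r:\KK(Y)\to\KK(\widetilde E)$. Under the Riemann--Hilbert correspondence, it is the restriction map $R\phi_*\CC_Y[d]\to R\phi_*\CC_{\widetilde E}[d]$. Put $\MM=\nu_+IC(Z)$. By the decomposition theorem, $\HH^0\KK(Y)$ is semisimple, and $\MM$ is the sum of its simple submodules with support of dimension $d$.

\begin{lemma}\label{split}
After enlarging $F$, there is a decomposition $\KK(Y)\cong\MM\oplus\RR$ in the derived category, extending the inclusion $\MM\subset\HH^0\KK(Y)$, such that

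(a) the restriction of $r$ to $\RR$ has a left inverse;

(b) the restriction of $r$ to $\MM$ factors through a finite sum of objects $\NN[j]$, where $\NN$ is a holonomic module and $j>0$.
\end{lemma}

\begin{proof}
First work over $\CC$. The decomposition theorem \cite{BBD,Sa1} gives
$$
\KK(Y)\cong\MM\oplus\RR,\qquad\RR=\bigoplus_i\RR^i[-i],\qquad\KK(\widetilde E)\cong\bigoplus_i\NN^i[-i],
$$
where $\RR^i$ and $\NN^i$ are semisimple and supported in dimension less than $d$. We have $\Hom(\MM,\NN^i[-i])=0$ for $i\ge0$, which proves (b).

For (a) we use a weight argument, as in \cite[8.2]{De}. Work with mixed Hodge modules on $Z$, and write $R\rho_*\QQ_Y[d]=IC^H\oplus R$. The complex $R$ is supported on $Z_{\rm sing}$, and $\HH^iR$ is pure of weight $d+i$. By proper base change, $R\rho_*\QQ_E[d]$ is the restriction of $R\rho_*\QQ_Y[d]$ to $Z_{\rm sing}$. So $R\to R\rho_*\QQ_E[d]$ is a split injection.

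The cone of $\QQ_E\to\QQ_{\widetilde E}$ has stalks of weight zero in degree zero, so it has weights at most $0$. As $\rho$ is proper, the kernel of
$$
\HH^i(R\rho_*\QQ_E[d])\to\HH^i(R\rho_*\QQ_{\widetilde E}[d])
$$
has weights at most $d+i-1$. It therefore meets $\HH^iR$ trivially. Applying the exact functor $\nu_+$, we see that $\HH^i(r):\RR^i\to\NN^i$ is injective for every $i$.

By semisimplicity, these maps have left inverses. Their sum is a morphism $s:\KK(\widetilde E)\to\RR$ such that $s\circ r|_\RR$ is the identity on cohomology. Hence $s\circ r|_\RR$ is invertible, which proves (a).

The modules $\MM$, $\RR^i$ and $\NN^i$ are defined over $\overline\QQ$. The spaces of morphisms between holonomic complexes are finite dimensional and commute with extension of scalars. So the lemma asserts that a system of polynomial equations over $\overline\QQ$ is solvable. Being solvable over $\CC$, it is solvable over $\overline\QQ$.
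\end{proof}

Now spread out over the ring of integers of $F$ with finitely many primes inverted. The complexes $\KK(Y)$ and $\KK(\widetilde E)$ are defined over this ring by the same formula, and have finitely generated cohomology over the Weyl algebra. By generic freeness, after inverting more primes their cohomology commutes with reduction. The finitely many morphisms and identities in Lemma \ref{split} also spread out. So the lemma holds modulo almost all $\pp$.

For a complex $\KK$ of modules over the Weyl algebra over $k$, put
$$
T(\KK)=H^0(\KK\otimes^L_{\DD_V}\OO_V).
$$
Then $T(\MM_\pp)=\pi_0(\MM_\pp)$, and $T(r)$ is the restriction map in de Rham cohomology of degree $d$. The functor $T$ vanishes on complexes with cohomology only in negative degrees. So $T(r)$ is zero on $T(\MM_\pp)$ by (b), and injective on $T(\RR_\pp)$ by (a). We conclude that
\begin{equation}\label{kernel}
\pi_0(\MM_\pp)\cong\Ker\Big(H^d_{DR}(Y_\pp)\to H^d_{DR}(\widetilde E_\pp)\Big).
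\end{equation}
This isomorphism does not depend on the chosen splitting. Indeed, it is the composition
$$
T(\MM_\pp)\to T(\HH^0\KK(Y)_\pp)\xleftarrow{\ \sim\ }T(\tau_{\le0}\KK(Y)_\pp)\to T(\KK(Y)_\pp).
$$
Hence it is $G(k)$-equivariant and $\OO_V^p$-linear.

Let $B$ be a smooth $k$-scheme of dimension less than $p$, with Frobenius twist $B'$. By \cite[Th\'eor\`eme 2.1]{DI}, a lifting of $B$ to $W_2(k)$ determines an isomorphism
$$
\bigoplus_a\Omega^a_{B'}[-a]\cong{\rm Fr}_*\Omega^\bullet_B
$$
in the derived category of $B'$. It commutes with pullback along any morphism $h$ of liftings. To see this, recall that its component of degree one is defined by local lifts of Frobenius. If $\Phi_1$ and $\Phi_2$ are such lifts on the source and target of $h$, then the difference between $h'\Phi_1$ and $\Phi_2h$, divided by $p$, is the required homotopy. The other components are antisymmetrized products of this one.

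For $p>d$ unramified in $F$, the morphism $\widetilde E_\pp\to Y_\pp$ lifts to $W_2(k)$. So do the automorphisms given by $G(k)$, using Teichm\"uller representatives for $k^\times$. Thus the right hand side of (\ref{kernel}) is equivariantly and $\OO_V^p$-linearly isomorphic to the Frobenius twist of
$$
\bigoplus_q\Ker\Big(H^q(Y_\pp,\Omega^{d-q})\to H^q(\widetilde E_\pp,\Omega^{d-q})\Big).
$$
In characteristic zero, the cohomology groups appearing here are finitely generated $\OO_Z$-modules. By generic freeness, they and the kernels commute with reduction modulo almost all $\pp$. So the last displayed space is $\sH(Z)_\pp$. This proves Theorem \ref{th2}.

\begin{remark}\label{intrinsic}
The proof of Lemma \ref{split} works in the derived category of mixed Hodge modules on $Z$. Applying the functor $H^0(Z,\gr^FDR(-))$ in place of $T$ gives
$$
\sH(Z)_\CC\cong H^0(Z,\gr^FDR(IC^H)),
$$
which does not involve the resolution.
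\end{remark}

\section{Dependence on $p$}

Suppose that the functions $f_{j,\pp}$ in (\ref{shape}) do not depend on $\pp$. Then, for fixed integers $a$ and $b$, the dimension of $HP_0(A_\pp)[ap+b]$ is the same for all large $p$. We give two examples in which this fails.

\subsection{A quotient singularity}

Let $G=\mu_{10}^5\rtimes S_5$ act on $W=\CC^5\oplus(\CC^5)^*$, with coordinates $x_i,y_i$. Let $\chi:G\to\mu_5$ be the character $(t_1,\dots,t_5;w)\mapsto\prod t_i^2$. Let $G$ act on $\CC^2$ by $\chi\oplus\chi^{-1}$, and put $U=W\oplus\CC^2$. Let $A=F[U]^G$ with its usual grading, where $F=\QQ(\mu_{10})$.

\begin{proposition}\label{mod5}
For large $p$, the space $HP_0(A_\pp)[3p+14]$ has dimension $2$ if $p\equiv\pm1\pmod5$, and is zero if $p\equiv\pm2\pmod5$.
\end{proposition}

\begin{proof}
We use (\ref{quot}). The first tensor factors there have bounded degrees. So, for large $p$, the degree $3p+14$ can only arise from a subgroup $P$ with $\dim U^P=2$, as the product of a class of degree $16$ and a twisted linear function on $U^P$. Either $U^P\subset W$, or $U^P=\CC^2$ and $P=\Ker\chi$.

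Let $T=\Gm$ act on $W$ by $(t,t^{-1})$ and trivially on $\CC^2$. This action is Hamiltonian and commutes with $G$, so it is trivial on each space $HP_0(F[U_P]^P)$. The subgroup $\mu_{10}\subset T$ lies in the center of $G$, and has no invariants in the twist of $W^*$. So the subgroups with $U^P\subset W$ contribute nothing.

Let $P=\Ker\chi$, so that $U_P=W$. The algebra $F[W]^P$ is spanned by symmetrizations of the monomials $x^ay^b$ for which all $a_i-b_i$ are congruent to the same number $2j$ modulo $10$. We call $j\in\ZZ/5$ the type; the types are the isotypic components for $G/P=\mu_5$. Let $h_j$ be the dimension of the part of type $j$ in $HP_0(F[W]^P)[16]$. The twisted linear functions on $\CC^2$ have types $\pm p$, so the dimension we want is $h_p+h_{-p}$.

A monomial of type $\pm2$ has degree at least $20$, so $h_{\pm2}=0$. A $T$-invariant monomial of type $1$ has degree at least $16$, with equality only for permutations of $x_1^2x_2^2x_3^2x_4^2y_5^8$. Let $u$ be the sum of these permutations. We claim that $u$ is not a sum of brackets.

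It suffices to consider brackets $\{f,g\}$ of degree $16$, type $1$ and $T$-weight zero, where $f$ and $g$ are homogeneous for all three gradings and $0<\deg f\le\deg g$. Then $\deg f\le9$, which forces $f$ to be a symmetric polynomial in the $x_iy_i$. So $g$ is $T$-invariant of type $1$ and of degree at most $16$. Hence $g$ is a multiple of $u$ and $f$ is a multiple of $\sum x_iy_i$, and $\{f,g\}=0$. This shows that $h_1=1$. Interchanging $x$ and $y$ gives $h_{-1}=1$.
\end{proof}

\begin{remark}
Formula (3.10) of \cite{CEJZ} gives dimension $2$ for all large $p$. It is deduced from (\ref{quot}) without taking into account that the Frobenius twist changes the action of $N(P)$. The correct version is (\ref{mainform}), and \cite[Conjecture 5.4]{CEJZ} needs the same correction. The examples worked out in that paper are not affected.
\end{remark}

\subsection{Supersingular primes}

The question of \cite{CEJZ} is posed for Poisson schemes. In that generality there is no analogue of Corollary \ref{periodic}.

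Let $C\subset\mathbb P^2$ be an elliptic curve over $\QQ$ without complex multiplication, given by a cubic $Q$. Let $B=\QQ[x,y,z]/(Q)$, with the bracket $\{x,y\}=Q_z$ and its cyclic permutations. The bracket has degree zero, so the Euler derivation $D$ of $B$ is Poisson. Put
$$
A=B[\epsilon_1,\epsilon_2]/(\epsilon_1,\epsilon_2)^2,\qquad\deg\epsilon_i=1.
$$
Extend the bracket and $D$ linearly in the $\epsilon_i$, and add the bivector $D\wedge\epsilon_2\partial_{\epsilon_1}$ to the bracket. The two factors of this bivector are commuting Poisson derivations, so the Jacobi identity holds. Then $\Spec A$ is a nonreduced Poisson cone with two leaves.

\begin{proposition}\label{supersing}
For large $p$, the space $HP_0(A_p)[p+1]$ has dimension $6$ if $C_p$ is supersingular, and dimension $3$ otherwise.
\end{proposition}

\begin{proof}
By \cite[Theorem 3.3]{CEJZ}, $HP_0(B_p)[p+1]=0$ and $\dim HP_0(B_p)[p]=3$. The brackets in $B_p\epsilon_1\oplus B_p\epsilon_2$ are spanned by the elements
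$$
\{f,g\}\epsilon_2\qquad\text{and}\qquad\{f,g\}\epsilon_1+gD(f)\epsilon_2,\qquad f,g\in B_p .
$$
So the dimension we want is $6-\dim J$, where $J\subset HP_0(B_p)[p]$ consists of the classes of the sums $\sum g_iD(f_i)$ of degree $p$ with $\sum\{f_i,g_i\}=0$.

In other words, $J$ consists of the classes of the contractions $\iota_D\alpha$, where $\alpha=\sum g_i\,df_i$ has degree $p$ and is closed away from the vertex. By Cartan's formula, $d\iota_D\alpha=p\alpha=0$. Since $B_p$ is normal, $\iota_D\alpha=f^p$ with $f\in B_p[1]$. Conversely, every such $f^p$ arises from $\alpha=f^{p-1}df$.

Let $\sigma$ be the symplectic form on the punctured cone. Then $\omega=\iota_D\sigma$ is the pullback of a nonzero regular $1$-form on $C_p$. The Cartier operator $\mathcal C$ gives a semilinear map
$$
B_p[p]\to H^0(C_p,\Omega^1(1)),\qquad g\mapsto\mathcal C(g\omega).
$$
Locally, $\mathcal C(g\sigma)=d\log u\wedge\mathcal C(g\omega)$, where $u$ is a fiber coordinate of the cone. The forms $\{f,g\}\sigma$ are exact, so our map kills brackets. It is surjective, because the obstruction lies in a quotient of $H^1(C_p,\OO(p))=0$. Comparing dimensions, we see that it is bijective on $HP_0(B_p)[p]$.

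The image of $f^p$ is $f\,\mathcal C(\omega)$, and $\mathcal C(\omega)=0$ exactly when $C_p$ is supersingular. So $\dim J=0$ in the supersingular case, and $\dim J=3$ otherwise.
\end{proof}

The supersingular primes of $C$ form an infinite set \cite{El} of density zero \cite{Se}. So for this algebra the functions $f_{j,p}$ are not determined by any congruence condition on $p$.

\begin{thebibliography}{CEJZ}

\bibitem[Be]{Be} A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).

\bibitem[CEJZ]{CEJZ} Y. Chen, P. Etingof, D. Jordan, M. Zhang, Poisson traces in positive characteristic, arXiv preprint, December 2011.

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge III, Publ. Math. IH\'ES 44 (1974).

\bibitem[DI]{DI} P. Deligne, L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, Invent. Math. 89 (1987).

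\bibitem[Do]{Do} C. Dodd, Differential operators, gauges, and mixed Hodge modules, arXiv:2210.12611.

\bibitem[El]{El} N. Elkies, The existence of infinitely many supersingular primes for every elliptic curve over $\QQ$, Invent. Math. 89 (1987).

\bibitem[ES1]{ES1} P. Etingof, T. Schedler, Poisson traces and $D$-modules on Poisson varieties, with an appendix by I. Losev, Geom. Funct. Anal. 20 (2010); arXiv:0908.3868.

\bibitem[ES2]{ES2} P. Etingof, T. Schedler, Poisson traces for symmetric powers of symplectic varieties, arXiv:1109.4712.

\bibitem[ES3]{ES3} P. Etingof, T. Schedler, Poisson traces, D-modules, and symplectic resolutions, Lett. Math. Phys. 108 (2018); arXiv:1705.00423.

\bibitem[Ha]{Ha} R. Hartshorne, On the De Rham cohomology of algebraic varieties, Publ. Math. IH\'ES 45 (1975).

\bibitem[Ka1]{Ka1} D. Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).

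\bibitem[Ka2]{Ka2} D. Kaledin, Geometry and topology of symplectic resolutions, arXiv:math/0608143.

\bibitem[KS]{KS} S. Kebekus, C. Schnell, Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities, J. Amer. Math. Soc. 34 (2021).

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, Birational geometry of algebraic varieties, Cambridge University Press, 1998.

\bibitem[Na]{Na} Y. Namikawa, Extension of 2-forms and symplectic varieties, J. Reine Angew. Math. 539 (2001).

\bibitem[PP]{PP} S. G. Park, M. Popa, Hodge symmetry and Lefschetz theorems for singular varieties, arXiv:2410.15638.

\bibitem[PS]{PS} N. Proudfoot, T. Schedler, Poisson--de Rham homology of hypertoric varieties and nilpotent cones, Selecta Math. 23 (2017); arXiv:1405.0743.

\bibitem[Sa1]{Sa1} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).

\bibitem[Sa2]{Sa2} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).

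\bibitem[Se]{Se} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, Publ. Math. IH\'ES 54 (1981).

\bibitem[SZ]{SZ} M. Sheng, Z. Zhang, On the decomposition theorem for intersection de Rham complexes, arXiv:1904.06651.

\bibitem[Ti1]{Ti1} B. Tighe, The Looijenga--Lunts--Verbitsky algebra for primitive symplectic varieties with isolated singularities, \'Epijournal G\'eom. Alg\'ebrique 9 (2025); arXiv:2211.06776.

\bibitem[Ti2]{Ti2} B. Tighe, Symmetries and vanishing theorems for symplectic varieties, arXiv:2410.07515.

\bibitem[Xi]{Xi} Z. Xin, Perverse-Hodge complexes for Lagrangian fibrations and symplectic resolutions, arXiv:2503.14890.

\bibitem[Zh]{Zh} Z. Zhang, De Rham--Higgs comparison for mixed Hodge modules in positive characteristic, arXiv:2507.15175.

\end{thebibliography}

\end{document}
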